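\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{theorem}{Theorem}
\newtheorem*{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{example}{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Alt}{\operatorname{Alt}}

\title[Cartan subalgebras and finite index]{The existence of Cartan subalgebras\\ is not stable under finite index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A II$_1$ factor with a Cartan subalgebra can have a subfactor, and an extension, of any given integer index $n\geq 2$ with no Cartan subalgebra. For $n=2$ this already happens for group measure space factors and for factors of finitely generated groups. The examples come from an exact criterion. For a suitable action of $\F_4$ on a countable set $I$, any finite dimensional tracial algebra $B\neq\C$ and any compact group $H$ of automorphisms of $(B,\tau)$, the factor $(B^{\otimes I}\rtimes\F_4)^H$ has a Cartan subalgebra if and only if $H$ leaves invariant a maximal abelian subalgebra of $B$.
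\end{abstract}

\maketitle

A \emph{Cartan subalgebra} of a finite von Neumann algebra $M$ is a maximal abelian $*$-subalgebra (MASA) $A\subset M$ whose normalizer $\mathcal N_M(A)$ generates $M$. By ([FM]), a II$_1$ factor has such a subalgebra exactly when it comes from a countable measure preserving equivalence relation and a scalar 2-cocycle. This property is invariant under amplifications. Apart from ultrapowers and their subalgebras, all von Neumann algebras below have separable predual.

We consider the following permanence problem. If $P\subset M$ are II$_1$ factors with finite Jones index ([J]) and one of them has a Cartan subalgebra, must the other have one? The answer is positive for hyperfinite factors ([C]), when the given Cartan subalgebra is HT (Section 7 in [P1]), and when $P$ contains a Cartan subalgebra of $M$ ([D], [JP]). Many factors are known to have no Cartan subalgebra (e.g.\ [V], [OP1], [PV], [I1]). To our knowledge, however, the problem has remained open even for $M=P\rtimes\Z/2\Z$.

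That case shows the difficulty. In a counterexample, the period two automorphism has to move every unitary conjugacy class of Cartan subalgebras of $P$ (Remark $1^\circ$). So uniqueness of the Cartan subalgebra must fail, as it does in ([CJ], [OP2], [SV]), and one must nevertheless control all Cartan subalgebras. The closest earlier result is due to Krogager and Vaes ([KV]). For certain crossed products $A_0^\Gamma\rtimes(\Gamma\times\Gamma)$, they show that each \emph{group measure space} Cartan subalgebra comes from an invariant one in the base $A_0$. As they point out, their proof needs the dual coaction of a group measure space decomposition, and it does not apply to general Cartan subalgebras.

We solve the problem in the negative, in both directions and for every integer index. Our starting point is Popa's idea in ([P3]): when $M$ is the crossed product of a core $Q$ by a \emph{torsion free} group, an intertwining bimodule into $Q$ can be upgraded to a unitary conjugacy, so that questions about $M$ become questions about the action on $Q$ modulo inner automorphisms. In ([P3]) this is applied to a second core, and here we apply it to a Cartan subalgebra. We then construct actions for which the resulting question is decided by a finite dimensional condition.

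\begin{definition}
Let $B$ be a finite dimensional C$^*$-algebra. A group $H\subset\Aut(B)$ is \emph{monomial} if some MASA of $B$ is globally invariant under $H$.
\end{definition}

A finite extension of a monomial group need not be monomial. We will use the following instances, in which $\Z_p$ stands for $\Z/p\Z$.

\begin{example}
Given $n\geq2$, choose a prime $p\equiv-1 \pmod{2n}$ and a $p$-th root of unity $\zeta\neq1$. The algebra $B=M_p(\C)$ has a basis of unitaries $W_v$, $v\in\Z_p^2$, with $W_vW_w=\zeta^{\det(v,w)}W_{v+w}$. The group $SL(2,\Z_p)$ acts on it by $W_v\mapsto W_{gv}$. Identify $\Z_p^2$ with the field with $p^2$ elements. The elements of norm one form a cyclic subgroup of $SL(2,\Z_p)$ of order $p+1$. Let $C$ be its subgroup of order $2n$, and put
$$H=\{\Ad W_v\}\rtimes C,\qquad H^0=\{\Ad W_v\}\rtimes\{\pm1\}.$$
Then $H/H^0\simeq\Z_n$. The $W_v$ are eigenvectors of the group $\{\Ad W_w\}$ with distinct characters. So the MASAs invariant under this group are the algebras $\operatorname{span}\{W_v\mid v\in L\}$, where $L\subset\Z_p^2$ is a line. A generator of $C$ is not in the prime field, so it fixes no line. Thus $H^0$ is monomial and $H$ is not.

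For $p=3$, $n=2$ there is a version inside a group algebra. Let $\Sigma=\Z_3^2\times\Z_3$, with product $(v,s)(w,t)=(v+w,s+t+\det(v,w))$, and let $C$ act on the first coordinate. Put $H=\operatorname{Inn}(\Sigma)\rtimes C$ and $H^0=\operatorname{Inn}(\Sigma)\rtimes\{\pm1\}$. Decomposing along the characters of the center of $\Sigma$ gives $\C\Sigma=\C^9\oplus M_3(\C)\oplus M_3(\C)$, and $H$ acts on each matrix summand as above. Again $H^0$ is monomial and $H$ is not, with $[H:H^0]=2$.
\end{example}

\begin{example}
Let $F$ be any finite group. For each cyclic subgroup $Z\neq\{e\}$ of $F$, Example 1 gives a non-monomial group $H_Z\subset\Aut(B_Z)$ and a surjection $\rho_Z:H_Z\to Z$ with monomial kernel. Choose sections $s_Z:F/Z\to F$ with $s_Z(Z)=e$, and put
$$B=\ell^\infty(F)\oplus\bigoplus_Z\bigoplus_{x\in F/Z}B_Z.$$
For $f\in F$, consider the automorphisms of $B$ which act on $\ell^\infty(F)$ as left translation by $f$, and which carry each summand $(Z,x)$ onto $(Z,fx)$ by an element of $\rho_Z^{-1}(s_Z(fx)^{-1}fs_Z(x))$. As $f$ varies, they form a finite group $H$ with a surjection $\rho:H\to F$. The kernel of $\rho$ is monomial. On the other hand, $\rho^{-1}(Z)$ preserves the summand $(Z,Z)$ and induces all of $H_Z$ on it. A MASA of $B$ is a direct sum of MASAs of the summands. Hence $\rho^{-1}(F')$ is non-monomial for every subgroup $F'\neq\{e\}$.
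\end{example}

\begin{example}
Let $U=\Z_2^3$ and $B=\mathcal B(\ell^2U)$, and let $H^0=GL(3,\Z_2)$ act through its permutation representation. The Fourier transform of $\ell^2U$ has order two and normalizes $H^0$, on which it induces the inverse transpose. Together they give a group $H=H^0\rtimes\Z_2\subset\Aut(B)$, which we claim is not monomial.

Suppose $H$ permutes eight orthogonal lines. The group $H^0$ is simple of order $168$, so it has an orbit of $7$ or $8$ lines. Its fixed vectors in $\ell^2U$ form a two dimensional space, which excludes an orbit of $8$ lines. The orbit of $7$ lines is then $H$-invariant. So some subgroup of index $7$ in $H^0$ is conjugate in $H^0$ to its inverse transpose. But the subgroups of index $7$ are the stabilizers of non-zero vectors and of non-zero functionals, and the inverse transpose interchanges these two conjugacy classes.
\end{example}

We now define the factors. Let $\Lambda\subset SL(2,\Z)$ be generated by
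$$S=\left\{\begin{pmatrix}1&2\\0&1\end{pmatrix},\begin{pmatrix}1&0\\2&1\end{pmatrix}\right\}.$$
This group is free on $S$, has finite index in $SL(2,\Z)$, and maps onto $SL(2,\Z_q)$ for every odd $q$. By Selberg's theorem ([S]; see Chapter 4 in [L]) there is a constant $c$ such that
\begin{equation}\label{gap}
\|\xi-P_\pi\xi\|^2\leq c\sum_{s\in S}\|\pi(s)\xi-\xi\|^2
\end{equation}
for every odd $q$, every unitary representation $\pi$ of $SL(2,\Z_q)$ and every vector $\xi$. Here $P_\pi$ is the projection onto the invariant vectors.

Starting from a root, construct inductively a tree whose vertices $v$ carry distinct odd primes $p_v$, such that the degree $d_v$ of $v$ is the order of $G_v=SL(2,\Z_{p_v})$. Let $I$ be the set of edges and $I_v$ the set of edges at $v$. Let $G_v$ act on $I$, simply transitively on $I_v$ and trivially elsewhere. If $V_1,V_2$ are the two classes of the bipartition of the vertices, then each family $\{I_v\}_{v\in V_r}$ is a partition of $I$. So the compact groups $K_r=\prod_{v\in V_r}G_v$, $r=1,2$, act on $I$. Let $\Lambda_r$ be a copy of $\Lambda$, with generating set $S_r$, mapped into $K_r$ by reduction modulo the primes $p_v$. Its image is dense, by the Chinese remainder theorem. We obtain an action on $I$ of
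$$\Gamma=\Lambda_1*\Lambda_2\simeq\F_4,$$
which is transitive because the tree is connected.

Let $B\neq\C$ be a finite dimensional C$^*$-algebra with a faithful trace state $\tau$, and write $B^I=\overline{\bigotimes}_{i\in I}(B,\tau)$. A permutation $k$ of $I$ induces an automorphism $\sigma_k$ of $B^I$. These automorphisms commute with the diagonal action of $\Aut(B,\tau)$. So the diagonal action extends to
$$N=B^I\rtimes_\sigma\Gamma,$$
fixing the canonical unitaries $u_g$. Since $\Gamma$ is ICC and acts ergodically on $B^I$, we have $L(\Gamma)'\cap N=\C$. Thus, for each closed subgroup $H\subset\Aut(B,\tau)$, the fixed point algebra $N^H=(B^I)^H\rtimes\Gamma$ is an irreducible subfactor of $N$. In particular $H$ acts outerly. If $H$ is finite, then $[N:N^H]=|H|$ and $N\rtimes H$ is an amplification of $N^H$.

\begin{theorem}
Let $H\subset\Aut(B,\tau)$ be a closed subgroup. The $\mathrm{II}_1$ factor $N^H$ has a Cartan subalgebra if and only if $H$ is monomial.
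\end{theorem}

Apply this to Example 2, with any faithful $H$-invariant trace state on $B$. The group $F=H/\ker\rho$ acts outerly on $P=N^{\ker\rho}$, and $P^{F'}=N^{\rho^{-1}(F')}$ for each subgroup $F'\subset F$. This gives:

\begin{corollary}
Every finite group $F$ has an outer action on a $\mathrm{II}_1$ factor $P$ with a Cartan subalgebra, such that for each subgroup $F'\neq\{e\}$ neither $P^{F'}$ nor $P\rtimes F'$ has a Cartan subalgebra. In particular, for every integer $n\geq2$, the existence of a Cartan subalgebra passes neither to irreducible subfactors of index $n$ nor to irreducible extensions of index $n$.
\end{corollary}

For index two, the factor with a Cartan subalgebra can be taken from either of the two constructions of Murray and von Neumann:

\begin{corollary}
$1^\circ$. There is a free ergodic probability measure preserving action of a countable group whose group measure space factor has a subfactor of index $2$, and an extension of index $2$, without Cartan subalgebras.

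$2^\circ$. There are finitely generated ICC groups $G_0\subset G$ with $[G:G_0]=2$ such that $L(G_0)$ has a Cartan subalgebra and $L(G)$ has none.
\end{corollary}

The proof of the Theorem rests on four lemmas. We first state the results on intertwining that we use. Let $M$ be a II$_1$ factor, and let $P\subset pMp$ and $Q\subset M$ be von Neumann subalgebras. One writes $P\prec_MQ$ if there are projections $p_0\in P$, $q\in Q$, a normal unital $*$-homomorphism $\theta:p_0Pp_0\to qQq$ and a non-zero partial isometry $v\in p_0Mq$ with $xv=v\theta(x)$ for all $x\in p_0Pp_0$.

\begin{itemize}
\item[(a)] $P\not\prec_MQ$ if and only if there are unitaries $w_n\in P$ with $\|E_Q(xw_ny)\|_2\to0$ for all $x,y\in M$ (2.1 and 2.3 in [P2]).
\item[(b)] If $A,C\subset M$ are MASAs and $A\prec_MC$, then there is a non-zero partial isometry $v$ with $v^*v\in A$, $vv^*\in C$ and $vAv^*=Cvv^*$ (A.1 in [P1]).
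\item[(c)] If $M=Q\rtimes\F_n$ for a trace preserving action of $\F_n$, $n\geq2$, and $A\subset M$ is a Cartan subalgebra, then $A\prec_MQ$ (a special case of Theorem 1.6 in [PV]).
\end{itemize}

Statement (c) takes over the role of the HT assumption in ([P3]). Our first lemma is the counterpart of (Lemma 1 in [P3]) for Cartan subalgebras.

\begin{lemma}
Let a torsion free group $\Gamma$ act by trace preserving automorphisms $\sigma_g$ on $(Q,\tau)$, and assume that $M=Q\rtimes\Gamma$ is a $\mathrm{II}_1$ factor. Let $A\subset M$ be a Cartan subalgebra with $A\prec_MQ$. After conjugation by a unitary of $M$, $A$ is a Cartan subalgebra of $Q$, and each $\sigma_g(A)$ is conjugate to $A$ by a unitary of $Q$.
\end{lemma}

\begin{proof}
Take $\theta:Ap_0\to qQq$ and $v$ as in the definition of $A\prec_MQ$. Since $vv^*\in Ap_0$, we have $Ap\prec_MQ$ for all non-zero projections $p\leq vv^*$ in $A$. As $\mathcal N_M(A)$ acts ergodically on $A$, the same holds for every non-zero projection $p\in A$. Let $C$ be a MASA of $Q$ containing $\theta(Ap_0)$. Then $A\prec_MC$.

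The Fourier components $x_gu_g$ of an element of $C'\cap M$ commute with $C$, and so do their polar parts. If $w\in C'\cap Qu_g$ is a partial isometry, then $w^*w$ and $ww^*$ lie in $C'\cap Q=C$. They therefore commute with $w$, and so they are equal. Take a maximal family of non-zero partial isometries $w_j\in C'\cap Qu_{g_j}$, $g_j\neq e$, with orthogonal supports. Put $w=\sum_jw_j$ and $r=w^*w\in C$. By maximality, $(C'\cap M)(1-r)=C(1-r)$. We have $w^n=\sum_jw_j^n$ with $w_j^n\in Qu_{g_j^n}$. Every $g_j$ has infinite order, so each Fourier coefficient of $w^n$ tends to $0$ in $\|\cdot\|_2$. It follows that
\begin{equation}\label{escape}
\lim_n\|E_Q(xw^ny)\|_2=0,\qquad x,y\in M.
\end{equation}

Let $\tilde C$ be a MASA of $M$ containing $C$ and $w$. By (b), there is a non-zero partial isometry $v_0$ with $v_0^*v_0\in A$, $f=v_0v_0^*\in\tilde C$ and $v_0Av_0^*=\tilde Cf$. If $fr\neq0$, then $\tilde Cfr$ is conjugate to a corner of $A$, so $\tilde Cfr\prec_MQ$. This contradicts (a) and \eqref{escape}, applied to the unitaries $w^nf$ of $\tilde Cfr$. Hence $f\leq1-r$ and $v_0Av_0^*\subset C\subset Q$.

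Call a partial isometry $v\in M$ \emph{good} if $v^*v\in A$ and $vAv^*\subset Q$. A sum of good partial isometries with orthogonal supports and orthogonal ranges is good. Let $v$ be a maximal good one, and suppose it is not unitary. Multiplying $v_0$ on the right by an element of $\mathcal N_M(A)$ and by a projection of $A$, we get a good $v_1\neq0$ with $v_1^*v_1\leq1-v^*v$. Since $M$ is a factor, $(1-vv^*)Qu_gv_1\neq0$ for some $g$. Replacing $v_1$ by $u_gv_1$, we may assume $g=e$. Then a non-zero subprojection of $f_1=v_1v_1^*$ is equivalent in $Q$ to a subprojection of $1-vv^*$. In a finite von Neumann algebra, every projection is equivalent to one in any given MASA ([K]). So this subprojection of $f_1$ can be chosen in the MASA $v_1Av_1^*$ of $f_1Qf_1$. If $y\in Q$ implements the equivalence, then $v+yv_1$ is good, which contradicts maximality. Thus $v$ is unitary, and we may assume $A\subset Q$.

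Let $\mathcal G_g$ be the set of partial isometries $w\in Qu_g$ with $w^*w,ww^*\in A$ and $wAw^*=Aww^*$. If $x=x_gu_g$ is a Fourier component of some $u\in\mathcal N_M(A)$, then $xa=(uau^*)x$ for $a\in A$. Hence $x\in uA$, and the polar part of $x$ belongs to $\mathcal G_g$. Since $A$ is regular in $M$, it follows that $\mathcal G_g$ spans a $\|\cdot\|_2$-dense subspace of $Qu_g$.

Each element of $\mathcal G_g$ extends to a maximal one, say $w=yu_g$. As $Q$ is finite, $1-ww^*=1-yy^*$ is equivalent in $Q$ to $1-y^*y=\sigma_g(1-w^*w)$. If these projections were non-zero, then by density $(1-ww^*)w'(1-w^*w)\neq0$ for some $w'\in\mathcal G_g$, and this element could be added to $w$. So $w$ is unitary, and $\sigma_g(A)=y^*Ay$. The case $g=e$ also shows that $\mathcal N_Q(A)$ generates $Q$.
\end{proof}

We return to the action of $\Gamma=\Lambda_1*\Lambda_2$ on $I$. Fix a sequence $(i_n)$ of distinct edges. Consider sequences of permutations of $I$, identifying two sequences that agree for large $n$. Let $\mathcal P$ be the group generated by all sequences in $K_1$ and all sequences in $K_2$. It contains the constant sequences in $\Gamma$. Denote by $\Alt(\Gamma)$ the group of finitely supported even permutations of the set $\Gamma$.

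\begin{lemma}
$1^\circ$. Each $g\in\Gamma\setminus\{e\}$ fixes only finitely many edges.

$2^\circ$. There is a constant $c'$ with $\|f\|\leq c'\sum_{s\in S_1\cup S_2}\|sf-f\|$ for all $f\in\ell^2I$.

$3^\circ$. For $\pi\in\Alt(\Gamma)$ and large $n$, let $\pi_n$ be the permutation of $I$ which sends $gi_n$ to $\pi(g)i_n$ for $g$ in the support of $\pi$, and fixes all other edges. Then $(\pi_n)\in\mathcal P$.
\end{lemma}

\begin{proof}
$1^\circ$. Write $g=g_m\cdots g_1$, with non-trivial letters taken alternately from $\Lambda_1$ and $\Lambda_2$. A non-trivial element of $\Lambda$ is trivial modulo only finitely many primes. So only finitely many edges are within distance $m$ of a vertex $v$ such that some $g_j$ is trivial modulo $p_v$. For any other edge $i$, consecutive terms of $i,g_1i,g_2g_1i,\dots,gi$ are distinct and have a common vertex, which lies alternately in $V_1$ and in $V_2$. This is a path without backtracking in a tree, so $gi\neq i$.

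$2^\circ$. Let $P_r$ be the projection onto the $\Lambda_r$-invariant vectors of $\ell^2I$. Its range has the orthonormal basis $d_v^{-1/2}1_{I_v}$, $v\in V_r$. Take unit vectors $\xi_r$ in the range of $P_r$, with coefficients $(a_v)_{v\in V_r}$. Let $w$ run over the vertices other than the root, and let $w^-$ be the parent of $w$. A vertex $v$ has at most $d_v$ children, and $d_v\geq24$. Therefore
$$|\langle\xi_1,\xi_2\rangle|\leq\sum_w\frac{|a_{w^-}||a_w|}{\sqrt{d_{w^-}d_w}}\leq\Big(\sum_w\frac{|a_{w^-}|^2}{d_{w^-}}\Big)^{1/2}\Big(\sum_w\frac{|a_w|^2}{d_w}\Big)^{1/2}\leq\frac2{\sqrt{24}}.$$
Thus $\|P_1P_2\|\leq1/2$, and so $\|f\|\leq2\|f-P_1f\|+2\|f-P_2f\|$. It remains to apply \eqref{gap} on each $\ell^2I_v$.

$3^\circ$. By $1^\circ$, the map $g\mapsto gi_n$ is injective on any given finite subset of $\Gamma$ once $n$ is large. So $\pi\mapsto(\pi_n)$ is a well defined homomorphism. Let $g\in\Gamma$, $s\in S_1$, $t\in S_2$. Let $v_n\in V_1$ and $w_n\in V_2$ be the endpoints of $gi_n$, and let $s_n\in G_{v_n}\subset K_1$ and $t_n\in G_{w_n}\subset K_2$ be the reductions of $s$ and $t$. Their supports $I_{v_n}$ and $I_{w_n}$ meet only in $gi_n$. Hence $s_nt_ns_n^{-1}t_n^{-1}$ is a 3-cycle on $\{gi_n,sgi_n,tgi_n\}$. This proves the statement for the 3-cycles on the triples $\{g,sg,tg\}$. These triples form a connected hypergraph on $\Gamma$, so the corresponding 3-cycles generate $\Alt(\Gamma)$.
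\end{proof}

Fix a free ultrafilter $\omega$ on $\mathbb N$. For an inclusion $A\subset Q$ of tracial von Neumann algebras, put $Q_\omega=Q'\cap Q^\omega$ and $A_\omega=Q'\cap A^\omega$.

The next lemma is the main analytic step. It starts from invariance of $A$ up to unitary conjugacy under two automorphisms, and yields exact invariance of $A_\omega$ under arbitrary sequences from a compact group. The proof combines Powers' comparison of states on the tails of an AF algebra ([Pw]) with the spectral gap \eqref{gap}. The use of spectral gap to pass from a dense subgroup to its profinite closure is in the spirit of ([I2]).

\begin{lemma}
Let $r\in\{1,2\}$ and let $\sigma$ be a trace preserving action of $K_r$ on $(Q,\tau)$. Assume that $Q$ is generated by an increasing sequence of invariant, unital, finite dimensional $*$-subalgebras $Q_m$, on each of which the action factors through a finite product of the groups $G_v$. Let $A\subset Q$ be a von Neumann subalgebra such that, for each $s\in S_r$, $\sigma_s(A)=v_sAv_s^*$ for some unitary $v_s\in Q$. Then for every sequence $(k_n)$ in $K_r$, the automorphism $\kappa=(\sigma_{k_n})_n$ of $Q^\omega$ satisfies $\kappa(A_\omega)=A_\omega$.
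\end{lemma}

\begin{proof}
Fix $m\leq l$ and put $C=Q_m'\cap Q_l$, a finite dimensional $K_r$-invariant algebra. Let $C\otimes C^{op}$ act on $L^2(\langle Q,e_A\rangle,Tr)$ by left and right multiplication. The unit vector $e_A$ defines the state
$$\varphi_A(x\otimes y^{op})=\langle xe_Ay,e_A\rangle=\tau(E_A(x)y).$$
For a unitary $v\in Q$, the state $\varphi_{vAv^*}$ is given by the vector $ve_Av^*$ of the same Hilbert space. If $w\in\mathcal U(Q_m)$, then $w$ commutes with $C$, so the vector $we_Aw^*$ gives $\varphi_A$. Since $\|ve_Av^*-we_Aw^*\|_{2,Tr}\leq2\|v-w\|_2$, we get
$$\|\varphi_{\sigma_s(A)}-\varphi_A\|\leq\delta_m:=4\max_{t\in S_r}\ \inf_{w\in\mathcal U(Q_m)}\|v_t-w\|_2,\qquad s\in S_r.$$
The numbers $\delta_m$ do not depend on $l$, and $\delta_m\to0$ by Kaplansky's density theorem.

Let $\pi(k)=\sigma_k\otimes\sigma_k^{op}$, viewed as a unitary representation of $K_r$ on $L^2(C\otimes C^{op},\tau\otimes\tau)$. It factors through $SL(2,\Z_q)$ for some odd $q$. Let $\xi$ be the positive square root of the density of $\varphi_A$ with respect to $\tau\otimes\tau$. Since $\varphi_{\sigma_k(A)}=\varphi_A\circ\pi(k)^{-1}$, the corresponding vector for $\sigma_k(A)$ is $\pi(k)\xi$. For positive unit vectors, the Powers--St\o rmer inequality ([PS]) gives
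$$\|\xi-\eta\|_2^2\leq\|\xi^2-\eta^2\|_1\leq2\|\xi-\eta\|_2.$$
So $\|\pi(s)\xi-\xi\|_2^2\leq\delta_m$ for $s\in S_r$. By \eqref{gap}, $\|\pi(k)\xi-\xi\|_2\leq2(2c\delta_m)^{1/2}$ for all $k\in K_r$. Hence $\|\varphi_A\circ\pi(k)-\varphi_A\|\leq\varepsilon_m:=4(2c\delta_m)^{1/2}$. Evaluating at $x\otimes(x^*)^{op}$, we obtain
\begin{equation}\label{tail}
\big|\,\|E_A(\sigma_k(x))\|_2^2-\|E_A(x)\|_2^2\,\big|\leq\varepsilon_m\|x\|^2,\qquad k\in K_r,
\end{equation}
for $x\in Q_m'\cap Q_l$. If $x\in Q_m'\cap Q$, then $E_{Q_l}(x)\in Q_m'\cap Q_l$. Letting $l\to\infty$, we see that \eqref{tail} holds on all of $Q_m'\cap Q$.

Now $Q_\omega=\bigcap_m(Q_m'\cap Q)^\omega$, so $\kappa(Q_\omega)=Q_\omega$. Since $\varepsilon_m\to0$, \eqref{tail} gives $\|E_{A^\omega}(\kappa(x))\|_2=\|E_{A^\omega}(x)\|_2$ for all $x\in Q_\omega$. Thus such an $x$ lies in $A^\omega$ if and only if $\kappa(x)$ does.
\end{proof}

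The last lemma is a standard consequence of the Connes--Feldman--Weiss theorem.

\begin{lemma}
If $A$ is a Cartan subalgebra of a hyperfinite tracial von Neumann algebra $Q$, then $A_\omega$ is maximal abelian in $Q_\omega$.
\end{lemma}

\begin{proof}
By ([CFW], [FM]), the equivalence relation of $A\subset Q$ is hyperfinite and its 2-cocycle is trivial. Thus $Q$ is generated by an increasing sequence of unital finite dimensional subalgebras $P_m$, each having matrix units $e^z_{ab}$ with $e^z_{aa}\in A$ and $e^z_{ab}Ae^z_{ba}=Ae^z_{aa}$. Multiplication by $\sum_ze^z_{11}$ identifies $P_m'\cap A\subset P_m'\cap Q$ with $\bigoplus_zAe^z_{11}\subset\bigoplus_ze^z_{11}Qe^z_{11}$. So $P_m'\cap A$ is a MASA of $P_m'\cap Q$.

Any $x\in Q_\omega$ is represented by a bounded sequence $x_n\in P_{m_n}'\cap Q$ with $\lim_\omega m_n=\infty$. The expectation of $x_n$ onto the MASA $P_{m_n}'\cap A$ lies in the closed convex hull of the conjugates of $x_n$ by unitaries of this MASA. So there are unitaries $a_n\in P_{m_n}'\cap A$ with $\|[a_n,x_n]\|_2\geq\frac12\|x_n-E_A(x_n)\|_2$. The sequence $(a_n)$ defines an element of $A_\omega$. If $x$ commutes with it, then $x\in A^\omega$.
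\end{proof}

\begin{proof}[Proof of the Theorem]
The case of a monomial $H$ is treated in the Proposition below. Assume that $N^H$ has a Cartan subalgebra $A$. Write $N^H=Q\rtimes\Gamma$, where $Q=(B^I)^H$. By (c) and Lemma 1, we may assume that $A$ is a Cartan subalgebra of $Q$ whose unitary conjugacy class in $Q$ is $\Gamma$-invariant.

For $r=1,2$, enumerate $V_r$, and let $I_m$ be the union of the sets $I_v$ over the first $m$ vertices. The algebras $Q_m=(B^{I_m})^H$ generate $Q$, as one sees by averaging over $H$, and they satisfy the assumptions of Lemma 3. Hence the natural action of $\mathcal P$ on $(B^I)^\omega$ leaves $A_\omega$ invariant. It therefore commutes with the trace preserving conditional expectation $E:(B^I)^\omega\to A_\omega$. By Lemma 4, $A_\omega$ is a MASA of $Q_\omega$.

For a finite set $J\subset\Gamma$, put $J_n=\{gi_n\mid g\in J\}$. We embed $B^J=\bigotimes_{g\in J}B$ into $(B^I)^\omega$ by placing, at stage $n$, the leg $g$ in position $gi_n$. These embeddings are compatible as $J$ grows. Through Lemma 2.$3^\circ$, the group $\Alt(\Gamma)$ acts on the algebras $B^J$ by permuting the legs. The sets $J_n$ eventually avoid each finite subset of $I$, so $B^J\cap Q_\omega=(B^J)^H$.

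\medskip
\emph{Step 1. We have $E(B^J)\subset B^J$ for every finite $J\subset\Gamma$.}

Let $x\in B^J$, and represent $y=E(x)$ by a bounded sequence $(y_n)$. Let $\mathcal P_J$ be the group of those $(k_n)\in\mathcal P$ for which $k_n$ fixes $J_n$ pointwise for large $n$. This group fixes $x$, and hence it fixes $y$.

For finite $W\subset I$, let $p_W$ be the projection of $L^2(B^I)$ onto $\bigotimes_{i\in W}(B\ominus\C1)$. These projections are mutually orthogonal, with sum $1$. Following an idea from ([KT]), we associate to $\xi\in L^2(B^I)$ a function $f_n^\xi\in\ell^2I$. It is $0$ on $J_n$, and
$$f_n^\xi(i)=\Big(\sum_{W\ni i}\frac{\|p_W\xi\|_2^2}{|W\setminus J_n|}\Big)^{1/2},\qquad i\notin J_n.$$
Summing the squares over $i$ gives $\|f_n^\xi\|=\|\xi-E_{B^{J_n}}(\xi)\|_2$. The triangle inequality gives $\|f_n^\xi-f_n^\eta\|\leq\|f_n^{\xi-\eta}\|\leq\|\xi-\eta\|_2$. Moreover, $\xi\mapsto f_n^\xi$ is equivariant for the permutations that fix $J_n$ pointwise. So the bounded sequence $f_n=f_n^{y_n}$ satisfies
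\begin{equation}\label{inv}
\lim_\omega\|k_nf_n-f_n\|=0,\qquad(k_n)\in\mathcal P_J.
\end{equation}

The even permutations of $\Gamma\setminus J$ give elements of $\mathcal P_J$. By \eqref{inv}, the number $\lim_\omega f_n(gi_n)$ is therefore the same for all $g\in\Gamma\setminus J$. It must be $0$, since $\Gamma\setminus J$ is infinite and $\sup_n\|f_n\|<\infty$. Also $f_n(gi_n)=0$ for $g\in J$. Consequently $\lim_\omega\|\pi_nf_n-f_n\|=0$ for \emph{every} $\pi\in\Alt(\Gamma)$.

Given $s\in\Gamma$, choose $\pi\in\Alt(\Gamma)$ with $\pi(sg)=g$ for all $g\in J$. Then $(\pi_ns)\in\mathcal P_J$, so
$$\lim_\omega\|sf_n-f_n\|\leq\lim_\omega\|\pi_nsf_n-f_n\|+\lim_\omega\|f_n-\pi_nf_n\|=0.$$
By Lemma 2.$2^\circ$, $\lim_\omega\|y_n-E_{B^{J_n}}(y_n)\|_2=\lim_\omega\|f_n\|=0$. As $B^J$ is finite dimensional, this means that $y\in B^J$.

\medskip
\emph{Step 2. Construction of an $H$-invariant abelian subalgebra $D\subset B$.}

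Choose five distinct elements of $\Gamma$ and label them $1,\dots,5$. Put $J=\{1,2,3\}$, identify $B^J$ with $B\otimes B\otimes B$, and let $A_J=A_\omega\cap B^J$. Let $D\subset B$ be the algebra generated by the center of $B$ and by the slices
$$(\mathrm{id}\otimes\psi)(a),\qquad a\in A_J,\quad\psi\in(B\otimes B)^*.$$
(Algebras of slices are familiar as the ``support algebras'' of [SW].) The set of slices is self-adjoint. It is also $H$-invariant, because $A_J\subset(B^J)^H$. So $D$ is an $H$-invariant $*$-algebra.

Let $a,a'\in A_J$. Some even permutation takes $1,2,3$ to $1,4,5$. Hence, in leg notation, both $a_{123}$ and $a'_{145}$ belong to $A_\omega$, and so they commute. Applying functionals to the legs $2,3$ and to the legs $4,5$, we see that any two slices commute. Thus $D$ is abelian.

Let $\theta$ be the automorphism of $(B^I)^\omega$ given by the 3-cycle $(1\,2\,3)$. We have $A_J\subset D\otimes B\otimes B$ and $\theta(A_J)=A_J$. Hence
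\begin{equation}\label{DDD}
A_J\subset D\otimes D\otimes D.
\end{equation}

\emph{Step 3. The algebra $D$ is maximal abelian in $B$.}

Write $B=\bigoplus_z\mathcal B(\mathcal H_z)$. Let $u_z\in\mathcal B(\mathcal H_z)^{\otimes3}$ be the cyclic permutation of the three factors of $\mathcal H_z^{\otimes3}$, and put $u=\sum_zu_z\in B^J$. Then $ux=\theta(x)u$ for all $x\in(B^I)^\omega$. The diagonal action of $\Aut(B)$ fixes $u$, so $u\in Q_\omega$.

Let $a=E(u)$. Since $\theta(A_\omega)=A_\omega$, we have $ax=\theta(x)a$ for $x\in A_\omega$. So the element $u^*a$ of $Q_\omega$ commutes with $A_\omega$, and hence belongs to $A_\omega$. Applying $E$ to it gives
\begin{equation}\label{ua}
u^*a=a^*a.
\end{equation}

By Step 1, $a\in A_J$. In view of \eqref{DDD}, it follows that $a=E_{A_J}(b)$, where $b=E_{D\otimes D\otimes D}(u)$. Each minimal projection $e$ of $D$ lies in a single summand $\mathcal B(\mathcal H_z)$. For minimal projections $e,e',e''$ of $D$ in that summand, $Tr(u_z(e\otimes e'\otimes e''))=Tr(ee'e'')$. Therefore
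$$b=\sum_e(\operatorname{rank}e)^{-2}\,\bar e,\qquad\text{where }\bar e=e\otimes e\otimes e.$$
In particular $b\geq0$, so $a\geq0$ and the support of $a$ dominates the support of $b$. Since $\bar e$ is minimal in $D\otimes D\otimes D$, we get $a\bar e=\lambda_e\bar e$ with $\lambda_e>0$, for every $e$. Multiplying \eqref{ua} by $\bar e$ gives $u^*\bar e=\lambda_e\bar e$. Thus the cyclic permutation acts as a scalar on $(e\mathcal H_z)^{\otimes3}$, which forces $\dim e\mathcal H_z=1$. All minimal projections of $D$ are therefore minimal in $B$. So $D$ is an $H$-invariant MASA, and $H$ is monomial.
\end{proof}

For the converse implication, the Cartan subalgebra can be written down.

\begin{proposition}
If $D\subset B$ is an $H$-invariant MASA, then $(D^I)^H$ is a Cartan subalgebra of $N^H$.
\end{proposition}

\begin{proof}
Write $D=L^\infty(X_0)$, where $|X_0|\geq2$, and $A=D^I=L^\infty(X)$, where $X=X_0^I$. Let $F$ be the finite group of permutations of $X_0$ induced by $H$. Then $\Gamma\times F$ acts on $X$, and
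\begin{itemize}
\item[$(*)$] if $(g,f)\neq(e,e)$, then for almost every $x$ the points $x$ and $(g,f)x$ differ in infinitely many coordinates.
\end{itemize}
For $g=e$ this is clear. For $g\neq e$, Lemma 2.$1^\circ$ provides infinitely many disjoint pairs $\{i,gi\}$. The corresponding events $x_{gi}\neq fx_i$ are independent and have the same positive probability, so $(*)$ follows from the Borel--Cantelli lemma.

In particular $\Gamma$ acts freely on $X$, so $A'\cap N=A'\cap B^I=A$. The $u_g$, together with the normalizers of $D$ in the tensor factors, normalize $A$ and generate $N$. So $A$ is a Cartan subalgebra of $N$. If $(x,y)$ belongs to its equivalence relation $\mathcal R$, then $y$ differs from some $gx$, $g\in\Gamma$, in only finitely many coordinates. An element of $(A^F)'\cap N$, viewed as a function on $\mathcal R$, is supported on the pairs with $y\in Fx$. By $(*)$, almost all such pairs are diagonal. Hence $(A^F)'\cap N=A$, and $A^F=A\cap N^H$ is a MASA of $N^H$.

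Let $N_0$ be the fixed point algebra of the kernel of $H\to F$. It contains $A$, so $A$ is a Cartan subalgebra of $N_0$ ([D], [JP]). The group $F$ acts on $N_0$ by automorphisms $\alpha_f$, with $N_0^F=N^H$. By $(*)$, there is a projection $p\in A$ with $\sum_f\alpha_f(p)=1$. Consider the partial isometries $w\in N_0$ that normalize $A$ and whose support and range each lie under one of the projections $\alpha_f(p)$. They span a dense subspace of $N_0$. For each of them, $\sum_f\alpha_f(w)$ is a partial isometry in $N^H$ that normalizes $A^F$. These sums span a dense subspace of $N^H$, so $A^F$ is regular in $N^H$.
\end{proof}

\begin{proof}[Proof of Corollary 2]
$1^\circ$. Take $B$ and $H^0\subset H$ as in Example 3. Since $B=\ell^\infty(U)\rtimes U$, we have
$$P:=N\rtimes H^0=L^\infty(U^I)\rtimes\big(U^{(I)}\rtimes(\Gamma\times H^0)\big),$$
where $U^{(I)}=\bigoplus_IU$ acts by translations. The action of $U^{(I)}$ is free and ergodic. The action of the whole group is then free, by $(*)$. The Fourier transform gives an outer action of $\Z_2$ on $P$ with $P\rtimes\Z_2=N\rtimes H$. Both $P\rtimes\Z_2$ and $P^{\Z_2}$ are amplifications of $N^H$, which has no Cartan subalgebra by the Theorem.

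$2^\circ$. Take $B=\C\Sigma$, with its canonical trace, and $H^0\subset H\subset\Aut(\Sigma)$ as in Example 1. Put
$$G=\Sigma^{(I)}\rtimes(\Gamma\times H),\qquad G_0=\Sigma^{(I)}\rtimes(\Gamma\times H^0).$$
These groups are finitely generated, because $\Gamma$ is transitive on $I$. They are ICC, because $L(G)=N\rtimes H$ and $L(G_0)=N\rtimes H^0$ are factors. These two factors are amplifications of $N^H$ and $N^{H^0}$, so the Theorem applies.
\end{proof}

\medskip
\noindent\textbf{Remarks. $1^\circ$.} Suppose that $\Z_2$ acts outerly on a II$_1$ factor $P$ and preserves the unitary conjugacy class of a Cartan subalgebra $A$. Then $A$ is regular in $M=P\rtimes\Z_2$. Also $A'\cap M=A+Aw$ for some normal partial isometry $w$, possibly zero. So $A'\cap M$ is abelian, and it is a Cartan subalgebra of $M$. The period two automorphism in Corollary 2.$1^\circ$ therefore fixes no unitary conjugacy class of Cartan subalgebras.

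\textbf{$2^\circ$.} For $B=M_2(\C)$ we have $\Aut(B)=SO(3)$, and the MASAs of $B$ correspond to the lines in $\mathbb R^3$. So $N^H$ fails to have a Cartan subalgebra precisely when $H$ is $SO(3)$ or the rotation group of a Platonic solid.

\textbf{$3^\circ$.} Our inclusions come from finite groups, so their indices are integers. We do not know whether the existence of a Cartan subalgebra can be lost in an inclusion of index $4\cos^2(\pi/5)$.

\end{document}
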